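\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{remark}[defi]{Remark}
\numberwithin{equation}{section}

\newcommand{\LL}{\mathcal{L}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\one}{\mathbf{1}}

\title{Erd\H{o}s barriers up to three shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Erd\H{o}s asked whether there are infinitely many $n$ such that $\omega(n-k)\leq k$ for all $1\leq k<n$. It is known that this holds in the range $k_0\leq k<n$ for some unspecified constant $k_0$. We prove unconditionally that one can take $k_0=4$, even if the prime factors are counted with multiplicity. The shifts $k=1,2,3$ remain open; the first two of them pose a problem of Sophie Germain type. The same proof gives infinitely many $n$ with $\Omega(n+k)\leq k+3$ for all $k\geq1$.
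\end{abstract}

\section{Introduction}

\subsection{State of the art}

A positive integer $n$ is called a \textit{barrier} for an arithmetic function $f$ if $m+f(m)\leq n$ for every $m<n$. Erd\H{o}s \cite{Erdos} raised the following problem, which also appears as \cite[B8]{Guy} and \cite[Problem 413]{Bloom}.

\begin{conj}\label{barrier}
The function $\omega$ has infinitely many barriers. In other words, there are infinitely many $n$ such that
\begin{equation}\label{ineq}
\omega(n-k)\leq k
\end{equation}
for all $1\leq k<n$.
\end{conj}

The first two inequalities are already a serious obstacle. They say that $n-1$ is a prime power and that $n-2$ has at most two prime divisors. With $\Omega$ in the place of $\omega$ and $n>4$, they say precisely that $(n-2)/2$ is a Sophie Germain prime.

A separate difficulty is that there are unboundedly many conditions. For a fixed tuple of linear forms, weighted sieves give good explicit bounds on the number of prime factors; see Heath-Brown \cite{HB}, Maynard \cite{MaynardK} and Lewulis \cite{Lewulis}. However, a typical $n$ violates (\ref{ineq}) for about $\log\log n$ values of $k$. The first result covering all shifts at once is due to Tao and Ter\"av\"ainen \cite{TT}, and it confirmed a conjecture of Erd\H{o}s and Straus.

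\begin{theorem}\label{TTthm}
There is a constant $C$ such that infinitely many $n$ satisfy $\Omega(n+k)\leq Ck$ for all $k\geq1$.
\end{theorem}

They suggested that their method might give (\ref{ineq}) for all sufficiently large $k$, and compared the small shifts, such as $k=1,2$, to the prime tuples conjecture. Lau \cite{Lau} then replaced $Ck$ by $C\log k$ for $k\geq2$, for shifts in either direction, and deduced the following.

\begin{theorem}\label{Lauthm}
There is a constant $k_0$ such that infinitely many $n$ satisfy (\ref{ineq}) for all $k_0\leq k<n$.
\end{theorem}

No numerical values are attached to these constants. Both proofs sieve each shift to a small level, and bound the number of its largest prime factors trivially.

\subsection{Distribution of almost primes in progressions}

We shall count the large prime factors as well, so we need an estimate of Bombieri--Vinogradov type. Our sieve has growing dimension, and a saving of a power of $\log x$ is not sufficient. We therefore use only scales without an exceptional zero, a device of Maier \cite{Maier}.

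By the Landau--Page theorem \cite[Chapter 14]{Davenport}, there is $c_0>0$ such that, for every $Q\geq3$, the $L$-functions of the real primitive characters of conductor at most $Q$ have between them at most one real zero greater than $1-c_0/\log Q$. We call $x$ \textit{regular} if, for $Q=\exp(\sqrt{\log x})$, they have no real zero greater than $1-c_0/(5\log Q)$.

There are arbitrarily large regular $x$. Indeed, if some $Q$ fails this condition because of a zero $\varrho$, define $Q'>Q$ by $1-\varrho=c_0/(2\log Q')$. Then $\varrho$ is the only zero allowed by the Landau--Page theorem for $Q'$, so $Q'$ satisfies the condition.

For $r\geq1$ put
\[
U_r=\{(u_1,\dots,u_r)\colon 0<u_1<\dots<u_r,\ u_1+\dots+u_r=1\},\qquad
d\sigma=\frac{du_1\cdots du_{r-1}}{u_1\cdots u_r}.
\]
Thus $U_1$ is a point of mass one. A \textit{box} $\mathcal B$ is a compact subset of $U_r$ whose projection to the first $r-1$ coordinates is a product of intervals $\mathcal B_1\times\dots\times\mathcal B_{r-1}$. We let $\beta_{\mathcal B}$ be the indicator function of the integers $p_1\cdots p_r$ with $\log p_i/\log x\in\mathcal B_i$ for all $i<r$. For integers of order $x$ the prime $p_r$ is the largest one, and the representation is unique, provided that $x$ is large.

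\begin{lemma}\label{BV}
Fix a box $\mathcal B$ and $\delta,\epsilon>0$. There is $c_1>0$ such that, for regular $x$ and any interval $I\subset[\epsilon x,3x]$,
\[
\sum_{q\leq x^{1/2-\delta}}\ \max_{(a,q)=1}\Bigg|\sum_{\substack{m\in I\\ m\equiv a\bmod q}}\beta_{\mathcal B}(m)-\frac1{\varphi(q)}\sum_{m\in I}\beta_{\mathcal B}(m)\Bigg|\ll x\exp\big(-c_1\sqrt{\log x}\big).
\]
\end{lemma}

This is a routine variant of the theorems of Bombieri--Vinogradov and Motohashi \cite{Motohashi}. We prove it in Section 2.

\subsection{The main result and the ideas behind it}

\begin{theorem}[Main Theorem]\label{MAIN}
There are infinitely many $n$ such that
\begin{equation}\label{mainineq}
\Omega(n-k)\leq k+3\qquad\text{for all }1\leq k<n.
\end{equation}
There are also infinitely many $n$ such that $\Omega(n+k)\leq k+3$ for all $k\geq1$.
\end{theorem}

In particular, Theorem \ref{TTthm} holds with $C=4$. Replacing $n$ by $n-3$ in (\ref{mainineq}), we find that Theorem \ref{Lauthm} holds with $k_0=4$.

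\begin{cor}
There are infinitely many $n$ such that $\omega(n-k)\leq\Omega(n-k)\leq k$ for all $4\leq k<n$.
\end{cor}

This falls short of Conjecture \ref{barrier} by the three inequalities with $k=1,2,3$, which we do not prove.

As in \cite{TT} and \cite{Lau}, we weight the multiples of a highly divisible number, and show that the average number of shifts violating (\ref{mainineq}) is less than one. We treat the first $K$ shifts, where $K$ is a large constant, by the multidimensional Selberg sieve of Maynard \cite{Maynard} and Tao, in the form given in \cite{Polymath}. The later shifts are handled by the Brun--Hooley sieve \cite{FH}, which uses a negligible part of the level of distribution.

The weighted probability that one of the first $K$ forms has exactly $r$ prime factors is an $(r-1)$-dimensional integral. Such integrals were used in \cite{GGPY} and \cite{MaynardK}, and for the multidimensional sieve in \cite{Lewulis}. They are hard to compute individually, and we need all of them. We instead evaluate their generating function at $1$, $-1$ and $2$, and its derivative at $\pm1$. This gives the mean number of prime factors separately for each parity, and with it good bounds for the tails. The remaining calculation can be done by hand.

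\subsection{Notation}

We reserve $p$ for primes. The functions $\omega$ and $\Omega$ count prime factors without and with multiplicity, while $\mu$ and $\varphi$ are the functions of M\"obius and Euler. We write $\one_E$ for the indicator of a statement $E$, $H_m=1+\frac12+\dots+\frac1m$, and $\|\cdot\|$ for the $L^2$ norm on $[0,\infty)^m$.

The variable $x$ tends to infinity through regular values, and $\LL=\log\log x$. Implied constants and $o(1)$ terms may depend on anything declared fixed, in particular on $J$ and $F$ below.

We write out the proof for the shifts $n-k$. For the shifts $n+k$ one only changes the sign of $k$ in the linear forms and congruences.

\subsection{Constructing the sieve}

Put $\delta=1/2000$. Fix an integer $J\geq4$ so large that
\begin{equation}\label{Jlarge}
\sum_{j>J}(2j^3+1)2^{-j}\leq\delta/2,
\end{equation}
and let $K=J^2$. We set
\[
w=\LL^5,\qquad W=\prod_{p\leq w}p^{\lceil2\LL\rceil},\qquad B=\frac{\varphi(W)}W\log x,\qquad
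\mathcal N=\{x<n\leq2x\colon W\mid n\}.
\]
For $n\in\mathcal N$ the inequality (\ref{mainineq}) is trivial when $k>2\log x$. If $k\leq2\log x$, then $k<2^{2\LL}$, so every prime $p\leq w$ divides $n-k$ and $k$ to the same power. In particular, for $k\leq K$ the number $L_k(n)=(n-k)/k$ is an integer coprime to $W$, and (\ref{mainineq}) is equivalent to
\begin{equation}
\Omega(L_k(n))<b_k,\qquad\text{where}\quad b_k=k+4-\Omega(k).
\end{equation}

\begin{defi}[Selberg weights]
Let $\mathcal I\subset\{1,\dots,K\}$. A function on $[0,\infty)^{\mathcal I}$ is \textit{admissible} if it is a finite sum
\[
F=\sum_\alpha\prod_{k\in\mathcal I}F_{\alpha,k}(t_k),
\]
where $F_{\alpha,k}\colon[0,\infty)\to\mathbf R$ is smooth and supported on $[0,\ell_{\alpha,k}]$, and $\sum_k\ell_{\alpha,k}\leq\frac14-\delta$ for each $\alpha$. With $f_{\alpha,k}(t)=\int_t^\infty F_{\alpha,k}$ we put
\[
\Lambda_F(n)=\sum_\alpha\prod_{k\in\mathcal I}\ \sum_{d\mid L_k(n)}\mu(d)f_{\alpha,k}\Big(\frac{\log d}{\log x}\Big).
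\]
\end{defi}

For the later shifts, let $z_j=x^{2^{-j}}$ and define, for $j>J$,
\[
\mathcal P_j=\{p\colon\max(w,z_{j+1})<p\leq z_j\},\qquad
N_j(n)=\#\Big\{p\in\mathcal P_j\colon p\mid\prod_{K<k\leq j^2}(n-k)\Big\}.
\]
The set $\mathcal P_j$ is empty unless $j\leq2\LL$. Hence only shifts $k\leq4\LL^2<w$ are sieved, and they are distinct modulo every prime $p>w$. Finally, we put
\begin{gather*}
\mathcal S=\{n\in\mathcal N\colon N_j(n)=0\text{ for all }j>J\},\\
V_j=\prod_{p\in\mathcal P_j}\Big(1-\frac{j^2-K}p\Big),\qquad V=\prod_{j>J}V_j,\qquad \XX=\frac{xV}{WB^K}.
\end{gather*}
Mertens' theorem gives $\sum_{p\in\mathcal P_j}1/p\leq\log2+o(1)$ uniformly in $j$. Thus, for large $x$,
\begin{equation}\label{sizes}
V_j\geq e^{-j^2},\qquad \XX\geq x\exp(-\LL^7).
\end{equation}

\subsection{Sketch of the proof}

Fix an admissible function $F$ of all $K$ variables with $\|F\|=1$. Our aim is to prove the positivity of
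\begin{align}\label{S}
S&=\sum_{n\in\mathcal S}\Big(1-\sum_{k\leq2\log x}\one_{\Omega(n-k)>k+3}\Big)\Lambda_F(n)^2\\
&=-(K-1)S_0+\sum_{k\leq K}\ \sum_{1\leq r<b_k}S_{k,r}-S',\nonumber
\end{align}
where
\begin{gather*}
S_0=\sum_{n\in\mathcal S}\Lambda_F(n)^2,\qquad
S_{k,r}=\sum_{\substack{n\in\mathcal S\\ \Omega(L_k(n))=r}}\Lambda_F(n)^2,\\
S'=\sum_{K<k\leq2\log x}\ \sum_{\substack{n\in\mathcal S\\ \Omega(n-k)>k+3}}\Lambda_F(n)^2.
\end{gather*}

For a function $G$ of one variable, with $g(t)=\int_t^\infty G$, we define
\begin{equation}\label{Mr}
\Delta_ug=\sum_{A\subset\{1,\dots,r\}}(-1)^{|A|}g\Big(\sum_{i\in A}u_i\Big),\qquad
M_r(G)=\int_{U_r}(\Delta_ug)^2\,d\sigma(u).
\end{equation}
We apply $M_r$ to $F$ as a function of $t_k$ alone, and put
\[
\pi_k(r)=\int_{[0,\infty)^{K-1}}M_r\big(F(t_1,\dots,t_{k-1},\,\cdot\,,t_{k+1},\dots,t_K)\big)\prod_{i\neq k}dt_i.
\]

\begin{prop}\label{P1}
We have $S_0\leq(1+e^{-J}+o(1))\XX$.
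\end{prop}

\begin{prop}\label{P2}
For $k\leq K$ and fixed $r\geq1$ we have
\[
S_{k,r}\geq\big((1-e^{-J})\pi_k(r)-o(1)\big)\XX.
\]
\end{prop}

\begin{prop}\label{P3}
We have
\[
S'\leq\Big(2\sum_{k>K}e^{600\sqrt k-k}+o(1)\Big)\XX.
\]
\end{prop}

Lemma \ref{moments} will show that each $\pi_k$ is a probability distribution. It then remains to find $F$ for which
\begin{equation}
\Upsilon(F)=\sum_{k\leq K}\ \sum_{r\geq b_k}\pi_k(r)
\end{equation}
is less than $1$ by a margin independent of $K$. In Section 4 we obtain $\Upsilon(F)<0.91$.

\section{Lemmata}

\subsection{Proof of Lemma \ref{BV}}

\begin{proof}
Write $\beta=\beta_{\mathcal B}$ and $Q=x^{1/2-\delta}$. There is a fixed $\eta>0$ such that all prime factors of any $m\in I$ with $\beta(m)=1$ exceed $x^\eta$. Hence only $O(x^{1-\eta})$ such $m$ have a common factor with a given $q\leq Q$. Passing to primitive characters, we bound the sum in the lemma by
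\begin{equation}\label{chars}
O(x^{1-\eta}\log x)+\sum_{v\leq Q}\frac1{\varphi(v)}\sum_{1<q\leq Q}\frac1{\varphi(q)}\ \sideset{}{^*}\sum_{\chi\bmod q}\Bigg|\sum_{\substack{m\in I\\(m,v)=1}}\beta(m)\chi(m)\Bigg|.
\end{equation}

Since $x$ is regular, the prime number theorem for characters \cite[Chapter 20]{Davenport} gives a constant $0<c_2<1$ such that
\[
\sum_{p\leq y}\chi(p)\ll y\exp\big(-2c_2\sqrt{\log x}\big)
\]
for $x^\eta\leq y\leq3x$ and primitive $\chi$ of conductor $1<q\leq\exp(\sqrt{\log x})$. We apply this to the largest prime factor of $m$. The terms of (\ref{chars}) with $q\leq Q_0=\exp(c_2\sqrt{\log x})$ then contribute $O(xQ_0^{-1}\log x)$.

We split the remaining range into intervals $R<q\leq2R$. For $r=1$ we use Vaughan's mean value theorem. For $r\geq2$ the inner sum is bilinear in $p_1\cdots p_{r-1}$ and $p_r$, both exceeding $x^\eta$, and we use the large sieve for bilinear sums with a cut-off on the product. Both estimates are in \cite[Chapter 28]{Davenport}. They bound the contribution of each interval by
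\[
\ll\big(xR^{-1}+x^{5/6}+x^{1-\eta/2}+x^{1/2}R\big)(\log x)^{O(1)}.
\]
As $Q_0\leq R\leq x^{1/2-\delta}$, the lemma follows.
\end{proof}

\subsection{The quantities $T^\pm$}

Following \cite{FH}, we put
\[
y_j=\sum_{h=0}^{2j^3}(-1)^h\binom{N_j}h,\qquad y_j'=\binom{N_j}{2j^3+1},
\]
\[
Y^+=\prod_{j>J}y_j,\qquad Y^-=Y^+-\sum_{l>J}y_l'\prod_{\substack{j>J\\ j\neq l}}y_j.
\]
We have $y_j=1$ if $N_j=0$, and $y_j=\binom{N_j-1}{2j^3}$ otherwise. Hence $0\leq y_j-\one_{N_j=0}\leq y_j'$, and replacing the factors one at a time gives
\begin{equation}\label{sandwich}
Y^-(n)\leq\one_{n\in\mathcal S}\leq Y^+(n)\qquad(n\in\mathcal N).
\end{equation}

Fix an admissible function $G$ of the variables indexed by $\mathcal I$. We expand the divisor sums in $\Lambda_G^2$, and write $\binom{N_j}h$ as a sum over sets of $h$ primes, each with a shift assigned to it. Terms in which one prime is assigned to two different shifts vanish, and we discard them. This gives
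\begin{equation}\label{expansion}
\Lambda_G(n)^2Y^\pm(n)=\sum_\nu\lambda_\nu\one_{n\equiv a_\nu\bmod q_\nu}\qquad(n\in\mathcal N),
\end{equation}
with $\lambda_\nu\ll1$. Each $q_\nu$ is square-free and coprime to $W$. Modulo each prime $p\mid q_\nu$, the class $a_\nu$ is one of the shifts in $\mathcal I\cup(K,4\LL^2]$. By admissibility and (\ref{Jlarge}),
\begin{equation}\label{moduli}
Wq_\nu\leq Wx^{1/2-3\delta/2}\leq x^{1/2-\delta},\qquad \#\{\nu\colon q_\nu=q\}\ll\LL\,(12\LL^2)^{\omega(q)}.
\end{equation}
For $A\geq1$ we have
\begin{equation}\label{divisorbound}
\sum_{q\leq x}\frac{\mu(q)^2A^{\omega(q)}}{\varphi(q)}\leq\exp(O(A\LL)),
\end{equation}
so (\ref{expansion}) has $O(x^{1/2})$ terms. Let $\rho(q)$ denote either $1/q$ or $1/\varphi(q)$, and define
\[
T^\pm(G,\rho)=\sum_\nu\lambda_\nu\rho(q_\nu).
\]

\begin{lemma}\label{T}
There are real numbers $\gamma^\pm$, depending only on $J$, such that $|\gamma^\pm-1|\leq e^{-J}$ and
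\[
T^\pm(G,\rho)=\big(\gamma^\pm\|G\|^2+o(1)\big)VB^{-|\mathcal I|}.
\]
\end{lemma}

\begin{proof}
We use the Fourier method of \cite{Polymath}. Extend a smooth compactly supported function $f$ from $[0,\infty)$ to $\mathbf R$, and apply Fourier inversion to $e^tf(t)$. We obtain
\begin{equation}\label{Fourier}
f(t)=\int_{\mathbf R}e^{-ct}\widehat f(\xi)\,d\xi,\qquad c=1+i\xi,
\end{equation}
with $\widehat f$ rapidly decreasing. By bilinearity it suffices to consider one pair of terms of $G$, with antiderivatives $(f_k)$ and $(g_k)$. Write $s_k=c_k/\log x$ and $s_k'=c_k'/\log x$. The contribution of this pair to $T^\pm$ is
\begin{equation}\label{integral}
\int E\,Z^\pm\prod_{k\in\mathcal I}\widehat f_k(\xi_k)\widehat g_k(\xi_k')\,d\xi_k\,d\xi_k',
\end{equation}
where
\[
E=\prod_{p>w}E_p,\qquad E_p=1-\rho(p)\sum_{k\in\mathcal I}\big(p^{-s_k}+p^{-s_k'}-p^{-s_k-s_k'}\big),
\]
and $Z^\pm$ arises from $Y^\pm$ on replacing each $\binom{N_j}h$ by the $h$-th elementary symmetric function of the numbers
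\[
v_p=\frac{(j^2-K)\rho(p)}{E_p}=\frac{j^2-K}p\Big(1+O\Big(\frac1p\Big)\Big)\qquad(p\in\mathcal P_j).
\]
The division by $E_p$ reflects the fact that a prime used in $Y^\pm$ cannot be used in $\Lambda_G^2$.

Let $Z_j$ and $Z_j'$ be the expressions which replace $y_j$ and $y_j'$. For large $x$ we have $\sum_{p\in\mathcal P_j}|v_p|\leq j^2$. Therefore both $|Z_j'|$ and $|Z_j-\prod_{p\in\mathcal P_j}(1-v_p)|$ are at most
\[
\sum_{h>2j^3}\frac{j^{2h}}{h!}\leq\sum_{h>2j^3}\Big(\frac e{2j}\Big)^h\leq e^{-2j^3}.
\]
Together with (\ref{sizes}), this gives
\begin{equation}\label{Zj}
|Z_j/V_j-1|\leq e^{-j^3}+O(j^2/w),\qquad |Z_j'/V_j|\leq e^{-j^3}.
\end{equation}
The $O$-terms add up to $o(1)$ over $j\leq2\LL$. For fixed $j$, the $h$-th symmetric function tends to $((j^2-K)\log2)^h/h!$, and $V_j\to2^{K-j^2}$. Thus $Z_j/V_j$ and $Z_j'/V_j$ tend to real limits depending only on $j$ and $J$. All these statements are uniform in the $\xi_k,\xi_k'$, and we conclude that
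\[
Z^\pm=(\gamma^\pm+o(1))V
\]
uniformly. By (\ref{Zj}), $|\gamma^\pm-1|\leq4\sum_{j>J}e^{-j^3}\leq e^{-J}$.

Next,
\[
E_p=\big(1+O(p^{-2})\big)\prod_{k\in\mathcal I}\frac{(1-p^{-1-s_k})(1-p^{-1-s_k'})}{1-p^{-1-s_k-s_k'}}.
\]
In particular $E\ll(\log x)^{O(1)}$, so the part of (\ref{integral}) in which some variable exceeds $\sqrt{\log x}$ in absolute value is negligible. In the remaining part the pole of $\zeta$ at $1$ gives $\prod_{p>w}(1-p^{-1-s})=(1+o(1))sW/\varphi(W)$ for each exponent $s$ above. Hence
\[
E=(1+o(1))B^{-|\mathcal I|}\prod_{k\in\mathcal I}\frac{c_kc_k'}{c_k+c_k'}.
\]
Finally, differentiating (\ref{Fourier}), we find that
\[
\iint\frac{cc'}{c+c'}\widehat f(\xi)\widehat g(\xi')\,d\xi\,d\xi'=\int_0^\infty f'(t)g'(t)\,dt.
\]
Summing over all pairs of terms gives $\|G\|^2$.
\end{proof}

\begin{lemma}\label{divis}
Let $K<k\leq2\log x$, and let $d\leq(3x)^{1/3}$ be coprime to $W$. Uniformly in $k$ and $d$,
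\[
\sum_{\substack{n\in\mathcal S\\ d\mid n-k}}\Lambda_F(n)^2\ll\frac{5^{\Omega(d)}}d\XX.
\]
If moreover $k\leq\LL$ and $\Omega(d)\leq\LL$, then the sum is at most $2\XX/d$ for large $x$.
\end{lemma}

\begin{proof}
We delete the prime factors of $d$ from the sets $\mathcal P_j$, which only enlarges $\mathcal S$, and apply the upper bound in (\ref{sandwich}). We then expand as in (\ref{expansion}) and count the integers in each residue class. The total error is $O(x^{1/2})=o(\XX/d)$.

The main term is $x/W$ times a sum of integrals of the form (\ref{integral}), with one change for each $p^a\parallel d$. The factor $E_p$ is replaced by $p^{-a}(1-p^{-s_i})(1-p^{-s_i'})$ if $p\mid k-i$ for some $i\leq K$, and by $p^{-a}$ otherwise. The bounds (\ref{Zj}) remain valid for the reduced sets $\mathcal P_j$. Each deleted factor of $E$ or of $V$ is $1+O(\LL^2/w)$. Therefore the new value of $EZ^+$ is $O(5^{\Omega(d)}d^{-1}|E|V)$, and integration gives the first claim.

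If $k\leq\LL$, no prime $p>w$ divides $k-i$. If also $\Omega(d)\leq\LL$, then the product of the deleted factors is $1+o(1)$, and the limits of $Z_j/V_j$ for fixed $j$ are unchanged. The proof of Lemma \ref{T} now gives the upper bound $(\gamma^++o(1))\XX/d$.
\end{proof}

\subsection{The integrals $M_r$}

\begin{lemma}\label{moments}
Let $G\colon[0,\infty)\to\mathbf R$ be smooth and supported on $[0,\frac14]$. Put $g(t)=\int_t^\infty G$ and $M_r=M_r(G)$. Then
\begin{equation}\label{m0}
M_1=g(0)^2,\qquad M_2=\int_0^{1/2}\frac{(g(0)-g(u))^2}{u(1-u)}\,du,
\end{equation}
and, with all sums taken over $r\geq1$,
\begin{align}
\sum M_r&=\|G\|^2,\qquad\qquad \sum(-1)^rM_r=0,\label{m1}\\
\sum rM_r&=g(0)^2+\int_0^1\int_0^{1-u}\big(G(t)-G(t+u)\big)^2\,dt\,\frac{du}u,\label{m2}\\
\sum(-1)^rrM_r&=\int_0^{1/4}\int_0^{1/4}G(t)G(t')\frac{t+t'}{1-t-t'}\,dt\,dt',\label{m3}\\
\sum2^rM_r&=2\|G\|^2+\int_0^1t(1-t)G'(t)^2\,dt.\label{m4}
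\end{align}
\end{lemma}

The second identity in (\ref{m1}) is the familiar parity phenomenon. The sum (\ref{m4}) corresponds to an average of the divisor function, which Heath-Brown \cite{HB} used to detect almost primes.

\begin{proof}
The formulae (\ref{m0}) are immediate from (\ref{Mr}). For $c=1+i\xi$ and $c'=1+i\xi'$ put
\[
h(u)=\frac{(1-e^{-cu})(1-e^{-c'u})}u,\qquad \Phi_z=\sum_{r\geq1}\frac{z^r}{r!}h^{*r},
\]
where $*$ denotes additive convolution on $[0,\infty)$. Since $h$ is bounded and continuous, $\Phi_z$ is continuous. By (\ref{Fourier}) we have $\Delta_ug=\int\prod_i(1-e^{-cu_i})\,\widehat g(\xi)\,d\xi$, so
\begin{equation}\label{gen}
\sum_{r\geq1}z^rM_r=\iint\Phi_z(1)\,\widehat g(\xi)\widehat g(\xi')\,d\xi\,d\xi'.
\end{equation}
To justify the interchanges, note that $|h(u)|\leq\min(2|c|,4/u)$, and that one of any $r$ numbers with sum $1$ is at least $1/r$. Hence
\[
|h|^{*r}(1)\leq4r^2(2+4\log|c|)^{r-1}.
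\]
For bounded $z$, the series of absolute values therefore grows at most polynomially in $|c|$. The same holds for its derivative in $z$.

By Frullani's formula, for $s>0$ the Laplace transform $\widetilde h(s)$ of $h$ satisfies
\[
\exp\widetilde h(s)=\frac{(s+c)(s+c')}{s(s+c+c')}.
\]
The Laplace transform of $\Phi_z$ is $\exp(z\widetilde h(s))-1$. For $z=1,-1,2$ it equals, respectively,
\[
\frac{cc'}{s(s+c+c')},\qquad\frac{-cc'}{(s+c)(s+c')},\qquad\frac{2cc'}{s(s+c+c')}+\frac{(cc')^2}{s^2(s+c+c')^2}.
\]
Inverting these, we obtain
\begin{align*}
\Phi_1(y)&=cc'\int_0^ye^{-(c+c')t}\,dt,\qquad\quad
\Phi_{-1}(y)=-cc'\int_0^ye^{-ct-c'(y-t)}\,dt,\\
\Phi_2(y)&=2\Phi_1(y)+(cc')^2\int_0^yt(y-t)e^{-(c+c')t}\,dt.
\end{align*}
Integration against $\widehat g$ turns $ce^{-ct}$ into $G(t)$, and $c^2e^{-ct}$ into $-G'(t)$. Thus (\ref{gen}) gives (\ref{m1}) and (\ref{m4}), because $G(t)G(1-t)=0$ on $[0,1]$.

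For the remaining identities we use $z\,\partial_z\Phi_z=z(h+h*\Phi_z)$. Write $G_u(t)=G(t)-G(t+u)$. Integration against $\widehat g$ turns $c(1-e^{-cu})e^{-ct}$ into $G_u(t)$, while $h(1)$ contributes $g(0)^2$. At $z=1$ this is (\ref{m2}). At $z=-1$ we get
\[
\sum(-1)^rrM_r=-g(0)^2+\int_0^1\int_0^{1-u}G_u(t)G_u(1-u-t)\,dt\,\frac{du}u.
\]
The inner integral vanishes unless $u\geq\frac12$, and then $G_u=G$. Substituting $t'=1-u-t$ and using $g(0)=\int_0^\infty G$, we arrive at (\ref{m3}).
\end{proof}

\section{Proofs of Propositions \ref{P1}, \ref{P2}, and \ref{P3}}

\subsection{Proof of Proposition \ref{P1}}

\begin{proof}
By (\ref{sandwich}) and (\ref{expansion}),
\[
S_0\leq\frac xW\,T^+(F,1/q)+O(x^{1/2}).
\]
The result follows from Lemma \ref{T} and (\ref{sizes}).
\end{proof}

\subsection{Proof of Proposition \ref{P2}}

\begin{proof}
Let $\mathcal B\subset U_r$ be a box, and let $G$ be an admissible function of the $K-1$ variables other than $t_k$. We first show that
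\begin{equation}\label{boxsum}
\sum_{n\in\mathcal N}\beta_{\mathcal B}(L_k(n))\Lambda_G(n)^2Y^\pm(n)=\big(\gamma^\pm\|G\|^2\sigma(\mathcal B)+o(1)\big)\XX.
\end{equation}
The number $m=L_k(n)$ runs over the class $-1\bmod W/k$ in an interval $I$ of length $x/k$. The shift $k$ does not occur in (\ref{expansion}), so each term there restricts $m$ to one reduced class modulo $q_\nu W/k$. Moreover $\varphi(W/k)=\varphi(W)/k$, and the prime number theorem gives
\[
\sum_{m\in I}\beta_{\mathcal B}(m)=(\sigma(\mathcal B)+o(1))\frac x{k\log x}.
\]
The main term of the left-hand side of (\ref{boxsum}) is therefore
\[
(\sigma(\mathcal B)+o(1))\frac x{WB}\,T^\pm(G,1/\varphi),
\]
which has the required value by Lemma \ref{T}.

The error attached to the modulus $qW/k$ is trivially $O(x/\varphi(q))$. By the Cauchy--Schwarz inequality, (\ref{moduli}), (\ref{divisorbound}) and Lemma \ref{BV}, the total error is
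\[
\ll\LL\Big(x\sum_{q\leq x}\frac{\mu(q)^2(12\LL^2)^{2\omega(q)}}{\varphi(q)}\Big)^{1/2}\Big(xe^{-c_1\sqrt{\log x}}\Big)^{1/2}
\ll x\exp\Big(O(\LL^5)-\frac{c_1}2\sqrt{\log x}\Big).
\]
This is $o(\XX)$ by (\ref{sizes}), and (\ref{boxsum}) follows.

For $u\in U_r$ define the admissible functions
\[
F^\alpha=\prod_{i\neq k}F_{\alpha,i}(t_i),\qquad F^u=\sum_\alpha(\Delta_uf_{\alpha,k})F^\alpha.
\]
By Fubini's theorem, $\pi_k(r)=\int_{U_r}\|F^u\|^2\,d\sigma(u)$. Suppose that $\mathcal B$ has diameter at most $\epsilon$, and fix $u\in\mathcal B$. If $\beta_{\mathcal B}(L_k(n))=1$ and $x$ is large, then
\[
\sum_{d\mid L_k(n)}\mu(d)f_{\alpha,k}\Big(\frac{\log d}{\log x}\Big)=\Delta_uf_{\alpha,k}+O(\epsilon),
\]
and consequently
\[
\Lambda_F(n)^2\geq\Lambda_{F^u}(n)^2-O(\epsilon)\sum_\alpha\Lambda_{F^\alpha}(n)^2.
\]
The implied constants here depend only on $F$ and $r$. We apply (\ref{sandwich}) and (\ref{boxsum}) to each square on the right. The integers $n$ with $\beta_{\mathcal B}(L_k(n))=1$ thus contribute to $S_{k,r}$ at least
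\[
\big(\gamma^-\|F^u\|^2-O(\epsilon)\big)\sigma(\mathcal B)\XX-o(\XX).
\]

Summing over finitely many disjoint boxes inside a fixed compact subset of $U_r$, we get a Riemann sum. We let $x\to\infty$, then $\epsilon\to0$, and finally exhaust $U_r$ by compact sets. This gives $\liminf S_{k,r}/\XX\geq\gamma^-\pi_k(r)$.
\end{proof}

\subsection{Proof of Proposition \ref{P3}}

\begin{proof}
Let $K<k\leq2\log x$ and $n\in\mathcal S$, and put
\[
r=\lceil k/4\rceil,\qquad y=\max\big(w,z_{\lceil\sqrt k\,\rceil}\big).
\]
By the definition of $\mathcal S$, the number $n-k$ has no prime factor in $(w,y]$. The primes $p\leq w$ contribute at most $\Omega(k)\leq k/4$ to $\Omega(n-k)$. Hence, if $\Omega(n-k)>k+3$, then $n-k$ has at least $3r$ prime factors greater than $y$, counted with multiplicity. The product $d$ of the smallest $r$ of them is at most $(3x)^{1/3}$.

By Mertens' theorem,
\[
\sum_{y<p\leq x}\frac1p\leq\lceil\sqrt k\,\rceil\log2+o(1)\leq\sqrt k.
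\]
Summing over all possible $d$, and using $60>e^4$, we get
\[
\sum_d\frac{5^r}d\leq60^{-r}\prod_{y<p\leq x}\Big(1-\frac{300}p\Big)^{-1}\leq e^{600\sqrt k-k}.
\]
By Lemma \ref{divis}, a shift $k\leq\LL$ contributes at most $2e^{600\sqrt k-k}\XX$ to $S'$, while a shift $k>\LL$ contributes $O(e^{600\sqrt k-k}\XX)$. The latter terms add up to $o(\XX)$.
\end{proof}

\section{Proof of the main theorem}

\subsection{Setup}

By (\ref{m1}) we have $\sum_r\pi_k(r)=1$. Inserting Propositions \ref{P1}--\ref{P3} into (\ref{S}), we obtain
\begin{equation}\label{final}
\frac S\XX\geq1-\Upsilon(F)-2J^2e^{-J}-2\sum_{k>J^2}e^{600\sqrt k-k}-o(1).
\end{equation}
The first thresholds $b_k$ are listed in Table A.

\begin{center}
Table A.\\[1mm]
\begin{tabular}{|c|c|c|c|c|c|c|c|c|c|c|}
\hline
$k$&1&2&3&4&5&6&7&8&9&10\\ \hline
$b_k$&5&5&6&6&8&8&10&9&11&12\\ \hline\hline
$k$&11&12&13&14&15&16&17&18&19&20\\ \hline
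$b_k$&14&13&16&16&17&16&20&19&22&21\\ \hline
\end{tabular}
\end{center}

Assume that $F$ is symmetric in $t_1,\dots,t_{10}$, so that $\pi_1=\dots=\pi_{10}$. We put
\begin{gather*}
I_1=\pi_1(1),\qquad I_2=\pi_1(2),\qquad I_+=\sum_rr\pi_1(r),\qquad I_-=\sum_r(-1)^rr\pi_1(r),\\
D_k=\sum_r(2^r-1)\pi_k(r).
\end{gather*}
Each parity has probability $\frac12$ by (\ref{m1}). Hence
\begin{align*}
\sum_{\substack{r\geq5\\ r\text{ odd}}}\frac{r-3}2\,\pi_1(r)&=\frac{I_+-I_--3}4+I_1,\\
\sum_{\substack{r\geq6\\ r\text{ even}}}\frac{r-4}2\,\pi_1(r)&=\frac{I_++I_--4}4+I_2.
\end{align*}
The number of $k\leq10$ with $b_k\leq r$ is $0$ for $r\leq4$. It equals $2,4,4,6,7,8,9$ for $r=5,\dots,11$, and $10$ for $r\geq12$. It is thus at most $\frac73\cdot\frac{r-3}2$ for odd $r\geq5$, and at most $4\cdot\frac{r-4}2$ for even $r\geq6$. Using Markov's inequality for $k>10$, we conclude that $\Upsilon(F)\leq\Upsilon^*(F)$, where
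\begin{equation}\label{star}
\Upsilon^*(F)=\frac73I_1+4I_2+\frac{19}{12}I_++\frac5{12}I_--\frac{23}4+\sum_{10<k\leq K}\frac{D_k}{2^{b_k}-1}.
\end{equation}

The right-hand sides in Lemma \ref{moments} are continuous with respect to the norm $\|G\|+\|G'\|$. Indeed, $(g(0)-g(u))^2\leq u\|G\|^2$ and $\|G_u\|\leq u\|G'\|$. They therefore define $\Upsilon^*(F)$ for every Lipschitz function $F$ with $\|F\|=1$ supported on
\[
\mathcal R=\Big\{t\in[0,\infty)^K\colon t_1+\dots+t_K\leq\tfrac14-2\delta=0.249\Big\}.
\]

Such a function is a limit of admissible functions, in $L^2$ together with its first derivatives. To see this, extend it evenly in each variable and mollify it. Then take a smooth partition of unity by product functions supported on small cubes, and approximate the mollified function in $C^1$ by a polynomial on each cube meeting its support. Averaging over permutations preserves the symmetry in $t_1,\dots,t_{10}$, and we may rescale to norm one. Thus it is enough to bound $\Upsilon^*$ for one Lipschitz function.

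\subsection{The upper bound for $\Upsilon^*$}

We take $F$ proportional to
\begin{equation}\label{choice}
(\theta-t_1-\dots-t_{10})_+^2\prod_{10<k\leq K}(\theta_k-t_k)_+,\qquad\theta=\frac9{40},\quad\theta_k=\frac35\,2^{-b_k/2},
\end{equation}
where $y_+=\max(y,0)$. Table A gives $\sum_{k=11}^{20}2^{-b_k/2}<0.0369$. For $k\geq21$ we use $2^{-b_k/2}\leq\sqrt k\,2^{-k/2-2}$. This majorant is less than $0.000792$ at $k=21$, and the ratio of its consecutive values is less than $0.724$, so its sum is less than $0.0029$. Hence
\begin{equation}\label{tailsum}
\sum_{k>10}2^{-b_k/2}<0.0398.
\end{equation}
In particular $\theta+\sum_k\theta_k<0.249$, so $F$ is supported on $\mathcal R$ for every $K$.

As a function of $t_1$, the expression (\ref{choice}) is a multiple of
\[
G(t)=(\ell-t)_+^2,\qquad\ell=\theta-t_2-\dots-t_{10}.
\]
Here $g(t)=(\ell-t)_+^3/3$ and $\|G\|^2=\ell^5/5$. Each of $I_1,I_2,I_\pm$ is therefore the average of the corresponding quantity in Lemma \ref{moments}, divided by $\|G\|^2$, with respect to the probability density proportional to $\ell^5(\theta-\ell)^8$ on $[0,\theta]$. We denote this average by $\langle\,\cdot\,\rangle$. The beta integral and its derivative give
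\begin{gather*}
\langle\ell\rangle=\frac{2\theta}5=\frac9{100},\qquad\langle\ell^2\rangle=\frac{7\theta^2}{40},\\
\Big\langle\log\frac1\ell\Big\rangle=\log\frac1\theta+H_{14}-H_5,\qquad
\Big\langle\ell\log\frac1\ell\Big\rangle=\langle\ell\rangle\Big(\log\frac1\theta+H_{15}-H_6\Big).
\end{gather*}
It is convenient to put
\[
A_0=\log\frac{40}9+H_{14}-H_5+\frac{67}{60}=\log\frac{40}9+H_{15}-H_6+\frac{73}{60}<3.5766.
\]

\subsubsection{Calculating $I_1$ and $I_2$}

We have $g(0)^2/\|G\|^2=5\ell/9$, so
\begin{equation}\label{I1}
I_1=\frac1{20}.
\end{equation}
Since $\frac1{u(1-u)}=\frac1u+\frac1{1-u}$ and $0\leq g(0)-g(u)\leq g(0)$, we have
\[
\frac{M_2}{g(0)^2}\leq\int_0^1\frac{(1-y^3)^2}{1-y}\,dy+\int_\ell^{1/2}\frac{du}u+\int_0^{1/2}\frac{du}{1-u}=\frac{73}{60}+\log\frac1\ell.
\]
Multiplying by $5\ell/9$ and averaging, we get
\begin{equation}\label{I2}
I_2\leq\frac{A_0}{20}<0.17883.
\end{equation}

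\subsubsection{Calculating $I_+$}

For $t>1-u$ we have $G_u(t)=G(t)$. The double integral in (\ref{m2}) therefore equals
\[
\int_0^1\|G_u\|^2\,\frac{du}u-\int_0^\ell G(t)^2\log\frac1{1-t}\,dt.
\]
The subtracted integral is at least $\int_0^\ell tG(t)^2\,dt=\ell\|G\|^2/6$. For $u\geq\ell$ we have $G_u=G$. For $u=\ell y$ with $0\leq y\leq1$,
\[
\frac{\|G_u\|^2}{\|G\|^2}=5\int_0^{1-y}\big((s+y)^2-s^2\big)^2\,ds+y^5=\frac{20}3y^2-10y^3+5y^4-\frac23y^5.
\]
The integral of this polynomial against $dy/y$ over $[0,1]$ is $67/60$. Consequently,
\begin{equation}\label{Iplus}
I_+\leq\Big\langle\frac{5\ell}9+\frac{67}{60}+\log\frac1\ell-\frac\ell6\Big\rangle=A_0+0.035<3.6116.
\end{equation}

\subsubsection{Calculating $I_-$}

On the support of the integrand in (\ref{m3}) we have $1-t-t'\geq\frac12$. Also $\int_0^\ell tG(t)\,dt=g(0)\ell/4$. The integral is thus at most $\ell g(0)^2$, and
\begin{equation}\label{Iminus}
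I_-\leq\frac59\langle\ell^2\rangle<0.005.
\end{equation}

\subsubsection{Calculating $D_k$}

For $k>10$ the function $F$ is a multiple of $(\theta_k-t_k)_+$ in the variable $t_k$. By (\ref{m1}) and (\ref{m4}),
\[
D_k=1+\frac{\theta_k^2/2-\theta_k^3/3}{\theta_k^3/3}=\frac3{2\theta_k}=\frac52\,2^{b_k/2}.
\]
Since $b_k\geq13$ for these $k$, the estimate (\ref{tailsum}) yields
\begin{equation}\label{Dk}
\sum_{10<k\leq K}\frac{D_k}{2^{b_k}-1}<\frac52\cdot\frac{8192}{8191}\cdot0.0398<0.1.
\end{equation}

\subsection{Proof of Theorem \ref{MAIN}}

Substituting (\ref{I1})--(\ref{Dk}) into (\ref{star}), we find that
\[
\Upsilon^*(F)<0.1167+0.7154+5.7184+0.0021-5.75+0.1<0.903
\]
for the function (\ref{choice}), whatever the value of $K$.

Choose $J$ satisfying (\ref{Jlarge}) and so large that the two terms involving $J$ in (\ref{final}) add up to less than $0.01$. By the approximation in Subsection 4.1, we may then fix an admissible $F$ with $\|F\|=1$ and $\Upsilon(F)<0.91$. Now (\ref{final}) gives $S\geq(0.08-o(1))\XX$.

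Thus, for every sufficiently large regular $x$, some term of (\ref{S}) is positive. The corresponding $n\in(x,2x]$ satisfies (\ref{mainineq}) for all $k\leq2\log x$, and hence for all $k<n$. For the opposite sign the range $k>2\log x$ is also trivial, since there $\Omega(n+k)\leq\log(2x+k)/\log2\leq k$. As there are arbitrarily large regular $x$, both parts of the theorem follow. \qed

\begin{remark}
To reach $k_0=3$ in Theorem \ref{Lauthm} by this argument, one would need weights for which $\Upsilon$ stays below a constant less than $1$ with the thresholds $k+3-\omega(k)$ in the place of $b_k$. We have not found such weights, nor shown that they do not exist.
\end{remark}

\end{document}
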